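# The Euclidean determinant as a product over quasinormal frequencies for stationary spacetimes with real-analytic horizons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the formula of Denef, Hartnoll and Sachdev, which writes the determinant of the Euclidean Klein–Gordon operator as a product over quasinormal frequencies, for stationary spacetimes with compact exterior and real-analytic non-degenerate horizons. The proof does not use separation of variables. It also yields a Pauli–Villars version of the formula and a polynomial bound on the number of frequencies, both of which allow anti-de Sitter ends.

## 1 Introduction

The Klein–Gordon equation outside a stationary horizon has a Lorentzian spectrum and a Euclidean one, and this paper proves an identity between them. We consider spacetimes $\mathbb R_t\times Y$ of dimension $n+1$ with metric
$$g=-N^2dt^2+h_{ij}(dx^i+w^idt)(dx^j+w^jdt),\tag{1}$$
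where $\partial_t$ is a timelike Killing field. The manifold $Y$ has compact closure, and it is bounded by non-degenerate horizons and possibly by a timelike boundary. The metric is assumed real-analytic only near the horizons. The precise assumptions are in §2.1. They hold for the static patch of de Sitter space, for Schwarzschild–de Sitter spacetimes, and for Schwarzschild or subextremal Kerr black holes in a corotating cavity.

Let $V$ be a real potential and let $z$ be the squared mass. The *quasinormal frequencies* $\lambda_j(z)$ are the numbers $\lambda$ for which
$$(-\Box_g+V+z)U=0$$
has a solution with time dependence $e^{-i\lambda t}$ that continues smoothly through the future horizon. We repeat them according to multiplicity.

Setting $t=-i\tau$, with $\tau$ periodic of period $\beta>0$, turns $-\Box_g+V$ into an elliptic operator $\Delta_\beta$. Its resolvent belongs to the Schatten class of order
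$$p=\lfloor (n+1)/2\rfloor+1 .$$
We write $\det(\Delta_\beta+z)$ for the regularized Fredholm determinant $\det_p(I+(z-z_1)(\Delta_\beta+z_1)^{-1})$, with $z_1$ a base point. It satisfies
$$\partial_z^p\log\det(\Delta_\beta+z)=(-1)^{p-1}(p-1)!\,\operatorname{tr}(\Delta_\beta+z)^{-p},\tag{2}$$
which fixes its logarithm up to a polynomial of degree less than $p$. When $1/\beta$ is the Hawking temperature of every horizon and $V$ is smooth, $\Delta_\beta$ acts on a smooth compact manifold. Its zeta-regularized determinant then satisfies (2) as well [Vor87], and may be used instead.

Denef, Hartnoll and Sachdev [DHS10] proposed that, on an arbitrary static background,
$$\frac1{\det(\Delta_\beta+z)}=e^{\mathrm{Pol}}\prod_j\frac{\beta|\lambda_j|}{4\pi^2}\left|\Gamma\Big(\frac{i\beta\lambda_j}{2\pi}\Big)\right|^2,\tag{3}$$
where Pol is a polynomial in the mass parameter. Each Gamma factor stands for a regularized product over the Matsubara frequencies $\omega_k=2\pi k/\beta$. Thus (3) says that the determinant is the divergent product $\prod_{j,k}(|\omega_k|+i\lambda_j)$. We give it a meaning through the function
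$$\zeta(s;z)=\sum_{k\in\mathbb Z}\sum_j\big(|\omega_k|+i\lambda_j(z)\big)^{-s}.\tag{4}$$
Let $z_0$ be the stability threshold defined in §2.2 (if $V\ge0$ then $z_0\le0$). For $z>z_0$ the numbers $i\lambda_j(z)$ are non-zero and have non-negative real part, and we use the principal branch in (4). Our main result is a proof of (3).

**Theorem 1.** *Make the assumptions of §2.1, with $V$ smooth up to the boundary, and let $\beta>0$. For $z>z_0$, the series (4) converges absolutely when $\operatorname{Re}s>n+1$. It extends meromorphically to $\mathbb C$, with no pole at $0$. There is a polynomial $\mathrm{Pol}$ of degree at most $(n+1)/2$ such that*
$$\det(\Delta_\beta+z)=\exp\big(\mathrm{Pol}(z)-\partial_s\zeta(0;z)\big)\qquad\text{for all }z>z_0 .$$

The assumptions of §2.1 also allow $V$ to have an inverse square singularity at the boundary. After conformal compactification, this covers Schwarzschild–anti-de Sitter black holes, and Kerr–anti-de Sitter black holes strictly below the Hawking–Reall bound. In this generality we prove the formula with Pauli–Villars regulators, which eliminate the polynomial.

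**Theorem 2.** *Make the assumptions of §2.1 and let $\beta>0$. Let $m_1,\dots,m_L>z_0$ and $c_1,\dots,c_L\in\mathbb R$ satisfy $\sum_ic_im_i^l=0$ for $0\le l<p$. Then $\sum_ic_i\zeta(s;m_i)$ converges absolutely for $\operatorname{Re}s>n+1$ and extends holomorphically to $\operatorname{Re}s>-1$. Moreover,*
$$\sum_ic_i\log\det(\Delta_\beta+m_i)=-\frac{d}{ds}\Big|_{s=0}\sum_ic_i\,\zeta(s;m_i).$$

The convergence of (4) comes from the following bound.

**Theorem 3.** *Under the assumptions of §2.1, for every $z\in\mathbb C$, the number of quasinormal frequencies of modulus less than $r$ is $\mathcal O(r^n)$ as $r\to+\infty$.*

Formula (3) is a standard tool in the physics of black holes. The argument in [DHS10] takes both sides to be meromorphic in the mass and matches their poles. It is checked there on thermal anti-de Sitter space, the BTZ black hole and de Sitter space, where the frequencies are explicit. See [AD10, KMS20] for the relation with Selberg zeta functions in these cases, [ADLS22, LP22] for a reformulation in terms of characters, and [ASV16] for a numerical approach to the divergence of the product.

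The closest earlier work is by Arnaudo, Bonelli and Tanzini [ABT24]. They derive the formula for backgrounds on which the equation separates into Heun equations, by computing the radial determinants with a Gelfand–Yaglom formula, and they regularize it with a zeta function of the form (4). Their examples include Kerr–de Sitter spacetimes, which our assumptions exclude. To our knowledge, neither the continuation of (4) nor the polynomial nature of the remainder had been proved outside the explicitly solvable cases, and there was no result without separation of variables.

Jézéquel [Jéz22] proved the bound of Theorem 3 for Schwarzschild–de Sitter spacetimes and for even asymptotically hyperbolic manifolds with analytic ends. Hitrik and Zworski [HZ24] showed that the exponent is optimal in the first case, and Stucker [Stu26] studied the counting problem for Schwarzschild black holes. Theorem 3 allows rotation and anti-de Sitter ends. For the spacetimes considered here, it gives the upper bound in the Weyl law conjectured in [JMMRA22].

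Our results have the following limits. We treat scalar fields only, we do not compute Pol, and we do not allow asymptotically flat ends. With an anti-de Sitter end, Theorem 2 lets the mass vary on an arbitrarily large compact region, but keeps the conformal dimension at infinity fixed. The dependence on that dimension, which is also considered in [DHS10], is not addressed. If the end is cut off by a wall, Theorem 1 applies with no such restriction.

### Idea of the proof

We start from the idea of [Jéz22]. In the method of Vasy [Vas13], the radial estimate at the horizon has a regularity threshold, so a given Sobolev space only sees a half-plane of frequencies. Jézéquel removes the threshold by a complex deformation localized near the horizon, where the coefficients are analytic. He then counts the frequencies in a disc with a Fredholm determinant.

To prove (3), the mass has to vary too, and we need one entire function of the frequency and the mass. The spaces of [Jéz22] depend on the size of the disc, so we carry out the deformation in another way. We double $Y$ across the horizon and move the normal coordinate $\rho$ into the complex plane near $\rho=0$. The term $\rho^{-1}\partial_\rho$, which is responsible for the threshold, becomes a harmless first order term. Regularity at the horizon is encoded in an invariant subspace of even holomorphic functions.

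This kind of deformation goes back to Aguilar–Combes [AC71] and Hunziker [Hun86]. The contour $\rho+i\epsilon$ appears in the double cone geometry of [SSS18], and it is related to quasinormal modes in [CIM23].

The result is an entire function $D(\omega,z)$ of finite order. For fixed $z$, its zeros are the numbers $-i\lambda_j(z)$. For fixed $\omega=|\omega_k|$, its zeros give the spectrum of the $k$-th Fourier mode of $\Delta_\beta$. Comparing these two descriptions yields the trace identity (11) below, from which Theorems 1 and 2 follow by a Mellin transform. A comparison of regularized sums of determinants in a related spirit can be found in [LV15].

### Structure of the paper

In §2 we give the assumptions and state Proposition 5, which contains Theorem 3 and the trace identity. We deduce Theorem 2 from it in §3 and Theorem 1 in §4. The complex deformation is set up in §5, and it is used in §6 to prove Proposition 5.

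## 2 A general statement

### 2.1 General assumption

Let $(X,h)$ be a compact Riemannian manifold of dimension $n\geq1$, possibly with boundary. Let $N$ be a smooth real function and $w$ a smooth real vector field on $X$. Let $V$ be a smooth real function on $X\setminus\partial X$. Let $\sigma$ be an involution of $X$ whose fixed set is a non-empty closed hypersurface $H$ disjoint from $\partial X$. We assume the following.

1. The objects $h,w,V$ are $\sigma$-invariant, and $N\circ\sigma=-N$. We have $\{N=0\}=H$, and $\kappa=|dN|_h$ is positive and locally constant on $H$.
2. The field $w$ vanishes to second order on $H$, and $|w|_h<|N|$ on $X\setminus H$.
3. The manifold $X$ and the objects $h,N,w,V$ are real-analytic near $H$.
4. Let $h'$ be the Riemannian metric on $X$ dual to $|\xi|_h^2-N^{-2}\xi(w)^2$, and let $d$ be the $h'$-distance to $\partial X$. Then $V=\mathcal O(d^{-2})$ and $\liminf_{d\to0}d^2V>-1/4$.

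The last condition is void if $\partial X=\emptyset$, and it holds if $V$ is smooth on $X$. We set $Y=\{N>0\}\setminus\partial X$ and define $g$ by (1).

**Remark 1.** The manifold $X$ is the Einstein–Rosen bridge, $H$ is the bifurcation surface and $\kappa$ is the surface gravity. Apart from analyticity, this is essentially the setting of [Gér21].

In the examples of §1, one uses static or corotating Boyer–Lindquist coordinates, and any wall is placed in the region where the horizon generator is timelike. Near a horizon $r=r_h$, the quantities $N^2/(r-r_h)$, $w/(r-r_h)$ and $(r-r_h)h_{rr}$ are analytic. Hence $\pm|r-r_h|^{1/2}$ is an analytic coordinate on the double.

For an anti-de Sitter black hole, we take $g=\Omega^2g_{\mathrm{AdS}}$, where $\Omega$ is a defining function of conformal infinity equal to $1$ on a compact region containing the horizon. A field of conformal dimension $\Delta>n/2$ gives a potential with $d^2V\to(\Delta-n/2)^2-1/4$. The parameter $z$ then adds $z\Omega^2$ to the squared mass.

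Let $(\rho,y)$ be Gaussian coordinates near $H$, with $\rho$ of the sign of $N$. Then $\sigma(\rho,y)=(-\rho,y)$ and $N=\kappa\rho(1+\mathcal O(\rho^2))$. Let $F\in C^\infty(Y)$ equal $\kappa^{-1}\log\rho$ for $0<\rho<\rho_0$ and vanish outside a slightly larger collar. In the coordinates
$$t_*=t+F,\qquad \mu=\rho^2,\qquad y,$$
the metric $g$ and the potential $V$ extend analytically across the future horizon $\{\mu=0\}$. The following definition is the usual one, see [Vas13, War15].

**Definition 1.** A *generalized mode* of frequency $\lambda\in\mathbb C$ is a solution of $(-\Box_g+V+z)U=0$ on $\mathbb R\times Y$ of the form
$$U=e^{-i\lambda t_*}\sum_{l=0}^{l_0}t_*^l\,v_l,\qquad v_l\in C^\infty(Y).$$
We require that the $v_l$ belong to $H^1_0$ near $\partial X$, and that they extend smoothly across $\mu=0$ in such a way that the equation still holds. The *multiplicity* of $\lambda$ is the dimension of the space of these modes. If it is not zero, $\lambda$ is a *quasinormal frequency*.

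### 2.2 The Euclidean operator

On functions $e^{\omega t}u(x)$, the operator $-\Box_g+V$ acts as
$$A(\omega)=-N^{-1}\operatorname{div}(N\nabla\,\cdot)+N^{-1}(\omega-w-\operatorname{div}w)N^{-1}(\omega-w)+V.\tag{5}$$
In this subsection, norms are those of $L^2(Y,N\,d\mathrm{vol}_h)$. For $u\in C_c^\infty(Y)$, the quadratic form of $A(\omega)$ is
$$\mathfrak a_\omega(u)=\mathfrak a_0(u)+2i\omega\,\mathfrak b(u)+\omega^2\|u/N\|^2,\tag{6}$$
where
$$\mathfrak a_0(u)=\|\nabla u\|^2-\|wu/N\|^2+\langle Vu,u\rangle,\qquad \mathfrak b(u)=\operatorname{Im}\langle u/N,wu/N\rangle .$$
By assumptions 2 and 4 and Hardy's inequality, $\mathfrak a_0(u)+C\|u\|^2$ is comparable to $\|\nabla u\|^2+\|u\|^2$ for large $C$. We define
$$z_0=-\inf_{\|u\|=1}\mathfrak a_0(u).$$

Fix an arbitrary $z_1>z_0$. Since $|\mathfrak b(u)|\le\|u/N\|\|\nabla u\|$, there are $\epsilon,c>0$ such that
$$\operatorname{Re}\mathfrak a_\omega(u)+z\|u\|^2\ge c\big(\|\nabla u\|^2+\|u\|^2+|\omega|^2\|u/N\|^2\big)\tag{7}$$
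for $z\ge z_1$ and for $\omega$ real or in the closed sector $S=\{|\operatorname{Im}\omega|\le\epsilon\operatorname{Re}\omega\}$. For these $\omega$ the form is sectorial and closable. From now on, $A(\omega)$ denotes the associated closed operator, that is, the Friedrichs extension. We set
$$\Delta_\beta=\bigoplus_{k\in\mathbb Z}A(\omega_k).$$

**Lemma 4.** *For $z\ge z_1$ and $\omega\in S\cup\mathbb R$, the singular values of $(A(\omega)+z)^{-1}$ satisfy $s_j\le C(j^{2/n}+|\omega|^2)^{-1}$.*

*Proof.* Let $B_0$ be the operator of the closure of the form $\|\nabla u\|^2+\|u\|^2$. Near $H$, this form is comparable to the product form with measure $\rho\,d\rho\,dy$. The eigenvalues of the latter are, up to a constant, sums of radial eigenvalues of a disc and eigenvalues of $H$. By Neumann bracketing and the Weyl law, the $j$-th eigenvalue of $B_0$ is at least $cj^{2/n}$.

Let $B=B_0+|\omega|^2$ and $u=(A(\omega)+z)^{-1}f$. Since $N$ is bounded, (7) gives
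$$c\|B^{1/2}u\|^2\le|\langle f,u\rangle|\le\|B^{-1/2}f\|\,\|B^{1/2}u\| .$$
So $(A(\omega)+z)^{-1}=B^{-1/2}B'B^{-1/2}$ with $B'$ uniformly bounded, and the result follows. ∎

Since $2p>n+1$, the resolvent of $\Delta_\beta$ is in the Schatten class of order $p$. We also get, uniformly for $z\geq z_1$,
$$\|(A(\omega)+z)^{-p}\|_{\mathrm{tr}}\le C\langle\omega\rangle^{n-2p}.\tag{8}$$
Set
$$\Theta(\omega,z)=\operatorname{tr}(A(\omega)+z)^{-p}.$$
For real $\omega$, the operator $A(\omega)$ commutes with complex conjugation, and $A(-\omega)=A(\omega)^*$. Hence $\Theta$ is even in real $\omega$, and
$$\operatorname{tr}(\Delta_\beta+z)^{-p}=\sum_{k\in\mathbb Z}\Theta(|\omega_k|,z).\tag{9}$$

### 2.3 General result

Let $M=2n+5$, and define
$$G(\omega,z)=\sum_j(\omega+i\lambda_j(z))^{-M}.\tag{10}$$

**Proposition 5.** *Under the assumptions of §2.1, the following hold.*

1. *For every $z\in\mathbb C$, the number of quasinormal frequencies of modulus less than $r$, counted with multiplicity, is finite and $\mathcal O(r^n)$.*
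2. *If $z>z_0$, then $\lambda_j(z)\ne0$ and $\operatorname{Im}\lambda_j(z)\le0$ for all $j$.*
3. *The function $\Theta$ extends holomorphically to a neighbourhood of $S\times[z_1,\infty)$ in $\mathbb C^2$.*
4. *There is $C>0$ such that $|\partial_\omega^M\Theta(\omega,z)|\le Cz^{-p-1}$ for $\omega\ge0$ and $z\ge C(1+\omega^2)$.*
5. *For $\omega\ge0$ and $z\ge z_1$,*
$$G(\omega,z)=\frac{(-1)^M}{(M-1)!}\int_z^\infty(z'-z)^{p-1}\,\partial_\omega^M\Theta(\omega,z')\,dz'.\tag{11}$$

The first point is Theorem 3.

## 3 Pauli–Villars regularization (proof of Theorem 2)

Let $z>z_0$. By points 1 and 2 of Proposition 5, for $t\ge0$ we have
$$\big|t+|\omega_k|+i\lambda_j\big|^2\ge c\,(t^2+k^2+j^{2/n}).$$
So (4) converges absolutely for $\operatorname{Re}s>n+1$. If $a\ne0$, $\operatorname{Re}a\ge0$ and $0<\operatorname{Re}s<M$, the Beta integral gives
$$a^{-s}=\frac{\Gamma(M)}{\Gamma(s)\Gamma(M-s)}\int_0^\infty t^{M-s-1}(t+a)^{-M}dt .$$
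The lower bound above justifies Fubini's theorem. For $n+1<\operatorname{Re}s<M$, we obtain
$$\zeta(s;z)=\frac{\Gamma(M)}{\Gamma(s)\Gamma(M-s)}\int_0^\infty t^{M-s-1}\sum_{k\in\mathbb Z}G(t+|\omega_k|,z)\,dt.\tag{12}$$

*Proof of Theorem 2.* Take $z_1=\min_im_i$. The function
$$\psi(z)=\sum_ic_i(z-m_i)_+^{p-1}$$
has compact support in $[z_1,\infty)$, because of the conditions on the $c_i$. Set
$$\Xi(t)=\int\psi(z)\sum_{k\in\mathbb Z}\Theta(t+|\omega_k|,z)\,dz,\qquad t\ge0 .$$
By (8), point 3 of Proposition 5 and Cauchy's estimates in $S$, we have
$$|\partial_\omega^l\Theta(\omega,z)|\le C_l\langle\omega\rangle^{n-2p-l}$$
for $\omega\ge0$ and $z\in\operatorname{supp}\psi$. Therefore $\Xi$ is smooth and $\Xi^{(l)}(t)=\mathcal O(\langle t\rangle^{n+1-2p-l})$.

From (11) and (12),
$$\sum_ic_i\zeta(s;m_i)=\frac{(-1)^M}{\Gamma(s)\Gamma(M-s)}\int_0^\infty t^{M-s-1}\,\Xi^{(M)}(t)\,dt .$$
The integral converges for $n+1-2p<\operatorname{Re}s<M$. As $n+1-2p\le-1$, this gives the continuation. Since $1/\Gamma(s)=s+\mathcal O(s^2)$, the derivative at $s=0$ is
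$$\frac{(-1)^M}{(M-1)!}\int_0^\infty t^{M-1}\Xi^{(M)}(t)\,dt=\Xi(0),$$
by integration by parts.

On the other hand, Taylor's formula gives
$$\sum_ic_if(m_i)=\frac{(-1)^p}{(p-1)!}\int\psi f^{(p)}\,dz$$
for every smooth $f$. With (2) and (9), we find $\sum_ic_i\log\det(\Delta_\beta+m_i)=-\Xi(0)$. ∎

## 4 The formula for a single mass (proof of Theorem 1)

In this section $V$ is smooth on $X$. We must continue $\zeta(s;z)$ for one value $z>z_0$ at a time. Adding this value to $V$, we may assume that it is $0$ and that $z_1=0>z_0$.

### 4.1 Asymptotics of the trace

**Lemma 6.** *There are continuous functions $\Theta_j$ on $(S\setminus\{0\})\times[0,\infty)$, holomorphic in $\omega$ in the interior of $S$, such that*
$$\Theta_j(r\omega,r^2z)=r^{n-2p-j}\Theta_j(\omega,z)\quad(r>0),\qquad|\Theta_j(\omega,z)|\le C_j|\omega|^{n-2p-j},$$
*and, for every $J$, uniformly for $\omega\in S$, $|\omega|\ge1$ and $z\ge0$,*
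$$\Theta(\omega,z)=\sum_{j<J}\Theta_j(\omega,z)+\mathcal O(|\omega|^{n-2p-J}).$$

*Proof.* Write $\mathcal P=(A(\omega)+z)^p$. By a partition of unity, it is enough to expand $\operatorname{tr}(\mathcal P^{-1}\chi)$ in two cases.

**First case:** $\chi$ is supported in a chart of $X$ that does not meet $\partial X$, but may meet $H$.

It follows from (5) that, in this chart,
$$\mathcal P=\sum_{|\alpha|+l+2m\le2p}c_{\alpha lm}(x)\,\omega^lz^mD^\alpha,\qquad\partial^\gamma c_{\alpha lm}=\mathcal O(N^{|\alpha|+2m-2p-|\gamma|}).$$
The terms with $|\alpha|+l+2m=2p$ have the symbol
$$\big(|\xi|_h^2+N^{-2}(\omega-i\xi(w))^2+z\big)^p .$$
If $\epsilon$ is small, its modulus is at least $c\Lambda^{2p}$, where $\Lambda^2=|\xi|^2+|\omega|^2N^{-2}+z$. Note that $N\Lambda\ge|\omega|\geq1$.

The usual parametrix recursion produces symbols $b_j$ that are rational in $(\xi,\omega,z)$ and homogeneous of degree $-2p-j$ in $(\xi,\omega,\sqrt z)$. By induction,
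$$|\partial_x^\gamma\partial_\xi^\alpha b_j|\le C\Lambda^{-2p-|\alpha|}N^{-|\gamma|}(N\Lambda)^{-j},$$
and $\mathcal P\operatorname{Op}(\sum_{j<J}b_j)=I-\operatorname{Op}(r_J)$ with $|r_J|\le C(N\Lambda)^{-J}$.

Let $B$ be the operator with kernel
$$\vartheta\Big(\frac{x-x'}{N(x)}\Big)\chi(x')\,(2\pi)^{-n}\int e^{i(x-x')\cdot\xi}\sum_{j<J}b_j(x,\xi)\,d\xi .$$
Here $\vartheta$ is a cutoff equal to $1$ near $0$. Its support is so small that $N(x)$ and $N(x')$ are comparable on the support of the kernel. Then $B$ preserves $C_c^\infty(Y)$, and $\mathcal PB=\chi-\mathcal R$.

For $J>n$, the kernel of $\mathcal R$ is supported in $|x-x'|\le cN(x)$ and is $\mathcal O(N(x)^{-n}|\omega|^{n-J})$. For the term containing $r_J$, this follows by integrating its bound in $\xi$. In the other terms a derivative falls on $\vartheta$, so $|x-x'|$ is comparable to $N(x)$. Each integration by parts in $\xi$ then gains a factor $(N\Lambda)^{-1}$. Schur's test now gives $\|\mathcal R\|=\mathcal O(|\omega|^{n-J})$.

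The operator $B=\mathcal P^{-1}(\chi-\mathcal R)$ is trace class, and its kernel is continuous because $2p>n$. Its trace is thus the integral of its kernel on the diagonal. With (8), we get
$$\operatorname{tr}(\mathcal P^{-1}\chi)=\sum_{j<J}(2\pi)^{-n}\iint\chi\,b_j\,d\xi\,dx+\mathcal O(|\omega|^{n-J}).$$
The $j$-th term has the required homogeneity, and it is bounded by $C|\omega|^{n-2p-j}\int N^{2p-n}dx$. Since $J$ is arbitrary, this settles the first case.

**Second case:** $\chi$ is supported away from $H$.

We use the classical calculus of elliptic boundary problems with a parameter ([AV64], [See69], [Gru96, Chapter 3]), in the following form. Let $Q(\eta)$ be a second order differential operator on a compact $n$-manifold with boundary, with the Dirichlet condition. Assume that it is polynomial in a parameter $\eta$ ranging in a closed cone, where $\eta$ counts as one derivative. Assume also that its principal symbol with parameter has positive real part for $(\xi,\eta)\neq0$. Then, for $2p>n$ and $|\eta|\to\infty$:

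- $\operatorname{tr}(Q(\eta)^{-p}\chi)$ has an asymptotic expansion whose $j$-th term is continuous and homogeneous of degree $n-2p-j$;
- if $\chi'$ and $\chi$ have disjoint supports, then $\chi'Q(\eta)^{-p}\chi$ is $\mathcal O(|\eta|^{-\infty})$ from $L^2$ to every Sobolev space.

We apply this to $Q=A(\omega)+z$ on $\overline Y$ with a thin collar of $H$ removed, and with $\eta=(\operatorname{Re}\omega,\operatorname{Im}\omega,\sqrt z)$. Let $\tilde\chi$ equal $1$ near $\operatorname{supp}\chi\cup\partial X$ and vanish near the removed collar. Then
$$\mathcal P\,\tilde\chi Q^{-p}\chi=\chi+\mathcal O(|\omega|^{-\infty}).$$
By (8), $\operatorname{tr}(\mathcal P^{-1}\chi)=\operatorname{tr}(Q^{-p}\chi)+\mathcal O(|\omega|^{-\infty})$, which gives the expansion. Its terms are holomorphic in $\omega$, since they are successively obtained as locally uniform limits of rescaled holomorphic functions. ∎

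### 4.2 Meromorphic continuation

**Lemma 7.** *There are numbers $g_j$ such that $G(\omega,0)\sim\sum_{j\ge0}g_j\,\omega^{n-M-j}$ as $\omega\to+\infty$.*

*Proof.* For $\omega\ge2$ and $r\ge0$, set
$$f(\omega,r)=\omega^{M+2p-n}(\partial_\omega^M\Theta)(\omega,\omega^2r).$$
By (11),
$$G(\omega,0)=\frac{(-1)^M}{(M-1)!}\,\omega^{n-M}\int_0^\infty r^{p-1}f(\omega,r)\,dr .$$
Lemma 6 and Cauchy's estimates give bounded continuous functions $f_j$ such that, uniformly in $r\ge0$,
$$e_J(\omega,r):=f(\omega,r)-\sum_{j<J}f_j(r)\omega^{-j}=\mathcal O(\omega^{-J}).\tag{13}$$
In particular $f$ is bounded. With point 4 of Proposition 5, this gives
$$|f(\omega,r)|\le C\omega^M\langle r\rangle^{-p-1}.\tag{14}$$

We claim that $f_j(r)=\mathcal O(\langle r\rangle^{-p-1/2})$. Fix $j$, let $\nu=1/(2M+2j)$ and take $J>j$. For $r\geq1$, write (13) at the $J$ points $\omega=lr^\nu$ with $l=2,\dots,J+1$. Inverting a Vandermonde matrix and using (14), we get
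$$|f_j(r)|\,r^{-\nu j}\le C_J\big(r^{\nu M-p-1}+r^{-\nu J}\big).$$
The claim follows by taking $J$ large.

Hence $e_J$ is both $\mathcal O(\omega^{-J})$ and $\mathcal O(\omega^M\langle r\rangle^{-p-1/2})$. A weighted geometric mean of these bounds gives
$$|e_J|\le C\omega^{M-J/(4p+2)}\langle r\rangle^{-p-1/4}.$$
This is integrable against $r^{p-1}dr$, and the power of $\omega$ tends to $-\infty$ with $J$. We may therefore integrate (13) term by term. ∎

*Proof of Theorem 1.* Apply the Euler–Maclaurin formula to each term of the expansion in Lemma 7. We obtain numbers $g'_j$ such that
$$\sum_{k\in\mathbb Z}G(t+|\omega_k|,0)\sim\sum_{j\ge0}g_j'\,t^{n+1-M-j},\qquad t\to+\infty .$$
So the integral in (12) extends meromorphically to $\operatorname{Re}s<M$, with at most simple poles, located at the integers $s\le n+1$. The factor $1/\Gamma(s)$ removes the pole at $0$.

Return to the original potential. The function
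$$z\mapsto\log\det(\Delta_\beta+z)+\partial_s\zeta(0;z)$$
is now defined for every $z>z_0$. By Theorem 2, all its divided differences of order $p$ vanish. It is therefore a polynomial of degree at most $p-1\le(n+1)/2$. ∎

## 5 Complex deformation around the horizon

We return to the general assumptions of §2.1.

### 5.1 The conjugated operator

Let $P(\omega)=e^{-\omega F}A(\omega)e^{\omega F}$, viewed as a differential operator and extended to $X\setminus H$ by $\sigma$-invariance. With $t_*$ as time coordinate, $-\Box_g+V$ is $P(\partial_{t_*})$.

**Lemma 8.** *We have*
$$P(\omega)=-\Delta_{h'}+V+L_0+\omega L_1+\omega^2L_2,$$
*where $L_0,L_1$ are $\sigma$-invariant operators of order one and $L_2$ is a $\sigma$-invariant function. Their coefficients are smooth on $X\setminus H$, up to $\partial X$. Near $H$, the coefficients of*
$$L_0+\rho^{-1}\partial_\rho,\qquad L_1+2\kappa^{-1}\rho^{-1}\partial_\rho,\qquad L_2$$
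*are real-analytic.*

*Proof.* The principal symbol of (5) is the dual of $h'$, so only the behaviour near $H$ needs to be checked. Put $\nu=\omega/\kappa$. The conjugation replaces $\partial_\rho$ by $\partial_\rho+\nu/\rho$.

The first term of (5) is $-\partial_\rho^2-(\rho^{-1}+b)\partial_\rho$ plus an analytic tangential operator, with $b$ analytic and odd. After conjugation, it equals
$$-(1+2\nu)\rho^{-1}\partial_\rho-\nu^2\rho^{-2}$$
plus an operator with analytic coefficients.

Next, write $w=\rho^2\tilde w$, with $\tilde w$ analytic and invariant. The $\rho$-component of $\tilde w$ is odd, so $\operatorname{div}w$, $wN/N$ and $wF$ are divisible by $\rho^2$. The second term of (5) therefore becomes $\omega^2N^{-2}$ plus an operator with analytic coefficients. Finally, $N^{-2}-(\kappa\rho)^{-2}$ is analytic. ∎

We decrease $\rho_0$ so that these analytic coefficients, those of $\Delta_{h'}$, and $V$ extend holomorphically to the disc $|\rho|<\rho_0$, with values in $C^\infty(H)$.

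### 5.2 Definition of the space

Let $\rho_1=\rho_0/2$. Choose an even function $\varphi\in C_c^\infty(\mathbb R)$ that is positive on $(-\rho_1,\rho_1)$ and zero elsewhere. For small $\theta\in\mathbb C$, set
$$\gamma_\theta(r)=r+\theta\varphi(r).$$
When $\theta$ is real, $(r,y)\mapsto(\gamma_\theta(r),y)$ extends by the identity to a diffeomorphism $\Phi_\theta$ of $X$.

Given an operator $L$ as above, let $L_\theta$ be obtained by substituting $\gamma_\theta(r)$ for $\rho$ and $\gamma_\theta'(r)^{-1}\partial_r$ for $\partial_\rho$. For real $\theta$, this is the conjugate of $L$ by $\Phi_\theta$.

Let $P_0=-\Delta_{h'}+V+C_0$. By Hardy's inequality, $P_0:H^1_0(X)\to H^{-1}(X)$ is bounded, and it is coercive if $C_0$ is large. The family $P_{0,\theta}$ is holomorphic in $\theta$. So, for every small enough $\delta>0$,
$$\operatorname{Re}\langle P_{0,\theta}u,u\rangle\ge c\|u\|_{H^1}^2\qquad\text{for }u\in H^1_0(X),\ |\theta|<2\delta.\tag{15}$$
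We also require $2\delta\sup\varphi<\rho_1/2$.

We call $v\in H_0^1(X)$ an *analytic vector* if $\theta\mapsto v\circ\Phi_\theta$ extends to a holomorphic map $\theta\mapsto v_\theta$ from $\{|\theta|<2\delta\}$ to $H^1_0(X)$. Analytic vectors in $L^2(X)$ are defined in the same way. Let $\mathcal A$ be the space of analytic vectors in $H^1_0(X)$ that are even, that is, $\sigma$-invariant. Our Hilbert space is
$$E=\text{the closure of }\{v_{i\delta}:v\in\mathcal A\}\text{ in }H^1_0(X).$$

Let $v\in\mathcal A$ and $|r|<\rho_1$. Functions in $H^1$ are continuous in $r$ with values in $L^2(H)$. Hence $\theta\mapsto v_\theta(r)$ extends $v$ holomorphically to the disc of centre $r$ and radius $2\delta\varphi(r)$. If two such discs meet, they share a real interval, so the extensions agree. Thus $v$ extends to an even holomorphic function, with values in $L^2(H)$, on the union $\mathcal U$ of these discs, and
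$$v_\theta(r)=v(\gamma_\theta(r)).$$

We write $\widetilde L$ for $L_{i\delta}$. Since $\gamma_{i\delta}$ never vanishes, the operators $\widetilde L_l$ have smooth coefficients on all of $X$. Define, on $H_0^1(X)$,
$$K(\omega,z)=\widetilde P_0^{-1}\big(\widetilde L_0+\omega\widetilde L_1+\omega^2\widetilde L_2+z-C_0\big)=K_0+\omega K_1+\omega^2K_2+zK_3 .$$
Then $\widetilde P_0(I+K(\omega,z))=\widetilde P(\omega)+z$.

**Lemma 9.** *The operators $K_l$ preserve $E$. Their singular values on $E$ are $\mathcal O(j^{-1/n})$ for $l=0,1$, and $\mathcal O(j^{-2/n})$ for $l=2,3$.*

*Proof.* Let $v\in\mathcal A$. We first show that $L_lv$ is an even analytic vector in $L^2$, with $(L_lv)_{i\delta}=\widetilde L_lv_{i\delta}$. This is clear except for the term $\rho^{-1}\partial_\rho v$.

Since $v$ is even, $\rho^{-1}\partial_\rho v$ is holomorphic on $\mathcal U$. This deals with the region $|r|\le\rho_1/2$. For $|r|\ge\rho_1/2$, the function $\gamma_\theta(r)$ does not vanish, and $(\gamma_\theta\gamma_\theta')^{-1}\partial_rv_\theta$ is holomorphic in $\theta$ with values in $L^2$.

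Next, let $f$ be an even analytic vector in $L^2$. By (15), $P_{0,\theta}^{-1}f_\theta$ is holomorphic in $\theta$ with values in $H_0^1$. For real $\theta$ it equals $(P_0^{-1}f)\circ\Phi_\theta$. So $P_0^{-1}f\in\mathcal A$, and
$$K(\omega,z)v_{i\delta}=\big(P_0^{-1}(P(\omega)+z-P_0)v\big)_{i\delta}.\tag{16}$$
The invariance of $E$ follows by density.

The operators $K_0,K_1$ factor through the inclusion $L^2\subset H^{-1}$, and $K_2,K_3$ factor through $H_0^1\subset H^{-1}$. The Weyl law for the Dirichlet Laplacian gives the bounds on $H^1_0(X)$. Restriction to $E$ does not increase singular values. ∎

From now on, $K(\omega,z)$ acts on $E$.

### 5.3 Return to the real domain

**Lemma 10.** *The map $v_{i\delta}\mapsto v$ extends to a bounded injection $\iota:E\to L^2(X)$. For $u\in E$, the function $\iota u$ is even and equals $u$ outside $\{|\rho|<\rho_1\}$. It is holomorphic in $\rho$ near $0$, with values in $L^2(H)$. In $\mathcal D'(Y)$ we have*
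$$P_0\,\iota\,(I+K(\omega,z))u=(P(\omega)+z)\,\iota u.\tag{17}$$
*The restrictions to $Y$ of the functions $\iota u$ are dense in $L^2(Y)$.*

*Proof.* Consider the lens
$$\mathcal L=\{r+it\varphi(r):|r|\le\rho_1,\ |t|\le\delta\}.$$
An element $v$ of $\mathcal A$ is holomorphic in the interior of $\mathcal L$. It is continuous on $\mathcal L$, because $v_{it}(r)$ is continuous in $(r,t)$ and $v_{it}(\pm\rho_1)$ does not depend on $t$. Its boundary values are $v_{i\delta}(r)$ on the upper arc and, by evenness, $v_{i\delta}(-r)$ on the lower arc. The maximum principle gives
$$\sup_{\rho\in\mathcal L}\|v(\rho)\|_{L^2(H)}\le C\|v_{i\delta}\|_{H^1}.$$

So $\iota$ is well defined and bounded. Moreover, $\iota u$ extends to a continuous function on $\mathcal L$, holomorphic inside, whose values on the upper arc are those of $u$. If $\iota u=0$, this extension vanishes, and so $u=0$.

Identity (17) holds for $u=v_{i\delta}$ by (16), and it extends to $E$ by continuity. Finally, $\mathcal A$ contains every even function in $C_c^\infty(X\setminus\partial X)$ that is a polynomial in $\rho^2$ for $|\rho|\le\rho_1$. The restrictions of these functions are dense in $L^2(Y)$. ∎

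**Lemma 11.** *Let $v$ and $f$ be even and holomorphic in $\rho$ near $0$, with values in $L^2(H)$ and $H^m(H)$ respectively, where $m\geq0$ is an integer. If $(P(\omega)+z)v=f$ for small $\rho>0$, then $v$ is holomorphic with values in $H^{m+2}(H)$, on a neighbourhood of $0$ that does not depend on $m$.*

*Proof.* The function $\rho^{-1}\partial_\rho v$ is holomorphic, and the equation extends to complex $\rho$. Let $Q(\rho)$ be the part of $P(\omega)$ with two tangential derivatives. It is strongly elliptic for small $\rho$. So, for large $C$, the operator $Q(\rho)+C$ has a holomorphic inverse that gains two derivatives on $H$.

All the other terms contain at most one tangential derivative, and $\partial_\rho$ preserves holomorphic functions with values in a Sobolev space. We therefore gain one derivative at a time until we reach $H^{m+2}(H)$. ∎

## 6 General construction (proof of Proposition 5)

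### 6.1 The determinant

By Lemma 9, the norm of $K(\omega,z)$ in the Schatten class of order $n+1$ is $\mathcal O(1+|\omega|^2+|z|)$. We set
$$D(\omega,z)={\det}_{n+1}(I+K(\omega,z)).$$
We use the standard properties of regularized determinants [Sim05, Chapter 9]. The function $D$ is entire on $\mathbb C^2$, and it vanishes exactly where $I+K$ is not invertible. Furthermore,
$$\log|D|\le C(1+|\omega|^2+|z|)^{n+1},\qquad d\log D=\operatorname{tr}\big((-K)^n(I+K)^{-1}dK\big).\tag{18}$$
Where $D\ne0$, let $R(\omega,z)=(I+K(\omega,z))^{-1}K_3$. The operator $R^p$ is trace class and depends holomorphically on $(\omega,z)$ in the trace norm.

**Lemma 12.** *Where $D\neq0$, we have*
$$\partial_z^p\partial_\omega^M\log D=(-1)^{p-1}(p-1)!\,\partial_\omega^M\operatorname{tr}R^p.\tag{19}$$
*There is $C>0$ such that, for $\omega\in\mathbb C$ and real $z\ge C(1+|\omega|^2)$, we have $D(\omega,z)\ne0$ and*
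$$|\partial_z^l\partial_\omega^M\log D(\omega,z)|\le Cz^{-1-l},\qquad0\le l\le p.\tag{20}$$

*Proof.* We have
$$(-K)^n(I+K)^{-1}K_3=R-\sum_{l<n}(-K)^lK_3 .$$
The sum is a polynomial in $\omega$ of degree less than $M$, and $\partial_zR=-R^2$. Differentiating the formula for $\partial_z\log D$ given by (18) yields (19).

For $u\in H^1_0(X)$, (15) gives
$$\operatorname{Re}\langle(\widetilde P(\omega)+z)u,u\rangle\ge c\|u\|_{H^1}^2-C(1+|\omega|)\|u\|_{H^1}\|u\|_{L^2}+\big(\operatorname{Re}z-C(1+|\omega|^2)\big)\|u\|_{L^2}^2 .$$
So there is $C_1$ such that $\|(I+K)u\|_{H^1}\ge c'\|u\|_{H^1}$ whenever $\operatorname{Re}z\ge C_1(1+|\omega|^2)$. Since $K$ is compact, $I+K$ is invertible on $E$ in this region, with uniformly bounded inverse. By (18), $\partial_\omega\log D=\mathcal O(|z|^{n+1})$ there.

Apply Cauchy's estimates on a polydisc of radii $c\sqrt z$ in $\omega$ and $z/2$ in $z$. They bound the left side of (20) by $Cz^{n+1-(M-1)/2-l}=Cz^{-1-l}$. ∎

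### 6.2 Comparison with the Euclidean operator

For $\operatorname{Re}\omega>0$ or $\omega=0$, define
$$J_\omega:E\to L^2(Y,N\,d\mathrm{vol}_h),\qquad J_\omega u=e^{\omega F}\iota u .$$
By Lemma 10, this map is bounded and injective, and its range is dense.

Suppose that $(I+K(\omega,z))u=K_3f$, with $u,f\in E$. The coefficient of $z$ in (17) gives $P_0\iota K_3f=\iota f$. Hence $(P(\omega)+z)\iota u=\iota f$ on $Y$. By elliptic regularity and Lemma 11, the function $J_\omega u$ is locally in $H^1$ and is in $H_0^1$ near $\partial X$. Near $H$, it is $\rho^{\omega/\kappa}$ times a holomorphic function with values in $H^2(H)$.

It follows that $J_\omega u$ lies in the closure of $C_c^\infty(Y)$ for the norm on the right side of (7). To see this, cut off at scale $\rho\sim\varepsilon$ when $\operatorname{Re}\omega>0$, and use a logarithmic cutoff when $\omega=0$. In the weak sense of the form $\mathfrak a_\omega$, we therefore have
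$$(A(\omega)+z)J_\omega u=J_\omega f.\tag{21}$$

**Lemma 13.** *If $z>z_0$, and if $\operatorname{Re}\omega>0$ or $\omega=0$, then $D(\omega,z)\ne0$.*

*Proof.* Suppose that $(I+K)u=0$, and let $\tilde u=J_\omega u$. By (21), $\mathfrak a_\omega(\tilde u)+z\|\tilde u\|^2=0$. If $\omega=0$, then $\tilde u=0$ by the definition of $z_0$. Otherwise, divide by $\omega$ and take the real part, using (6):
$$\operatorname{Re}\omega\left(\frac{\mathfrak a_0(\tilde u)+z\|\tilde u\|^2}{|\omega|^2}+\|\tilde u/N\|^2\right)=0 .$$
Again $\tilde u=0$, and thus $u=0$. ∎

**Lemma 14.** *Let $\omega\in S$ and $z\in\mathbb C$. Then $D(\omega,z)\ne0$ if and only if $A(\omega)+z$ is invertible. In that case,*
$$\operatorname{tr}R(\omega,z)^p=\operatorname{tr}(A(\omega)+z)^{-p}.$$

*Proof.* Fix a large real $z'$. By (21),
$$J_\omega R(\omega,z')=(A(\omega)+z')^{-1}J_\omega .$$
Both $R(\omega,z')$ and $(A(\omega)+z')^{-1}$ are compact. Let $\Pi$ and $\Pi'$ be their Riesz projectors at a non-zero complex number. Then $J_\omega\Pi=\Pi'J_\omega$.

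Since $J_\omega$ is injective, it embeds the range of $\Pi$ in the range of $\Pi'$. Since $J_\omega$ has dense range and $\Pi'$ has finite rank, this embedding is onto. The two compact operators thus have the same non-zero eigenvalues, with the same algebraic multiplicities.

The lemma follows from the identity
$$I+K(\omega,z)=(I+K(\omega,z'))\big(I+(z-z')R(\omega,z')\big),$$
its analogue for $A(\omega)$, and Lidskii's theorem. ∎

For every $z\in\mathbb C$, (7) shows that $A(\omega)+z$ is invertible for large $\omega>0$. So $D(\cdot,z)$ is never identically zero. By (18), its order is at most $2n+2<M$. Hadamard's theorem gives
$$G_\delta(\omega,z):=\frac{(-1)^{M-1}}{(M-1)!}\partial_\omega^M\log D(\omega,z)=\sum_{D(\omega',z)=0}(\omega-\omega')^{-M},\tag{22}$$
where zeros are repeated according to their order.

Let $\omega\ge0$ and $z\ge z_1$. By (20), we may use Taylor's formula in $z$ with base point at $+\infty$. With (19) and Lemma 14, it gives
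$$G_\delta(\omega,z)=\frac{(-1)^M}{(M-1)!}\int_z^\infty(z'-z)^{p-1}\partial_\omega^M\Theta(\omega,z')\,dz'.\tag{23}$$
The right side does not involve $\delta$. Since $G_\delta$ is meromorphic on $\mathbb C^2$, it does not depend on $\delta$ at all. By (22), *the zeros of $D(\cdot,z)$ and their orders are independent of $\delta$, for every $z\in\mathbb C$.*

### 6.3 Identification of the frequencies

We use two known results. The first is the theory of Keldysh and Gohberg–Sigal ([GS71], [KM99, Appendix A]). Let $I+K(\omega)$ be a polynomial pencil, with $K(\omega)$ compact, that is invertible at some point. The trace of the residue of $(I+K)^{-1}\partial_\omega K$ at $\omega_0$ is the dimension of the space of solutions of
$$(I+K(\partial_t))U=0,\qquad U=e^{\omega_0t}\times(\text{a polynomial in }t).$$
This number does not change when the pencil is multiplied by holomorphic invertible families. For our pencil $I+K(\cdot,z)$, we denote this space of solutions by $\mathcal M_\delta(\omega_0)$. By (18), its dimension is the order of vanishing of $D(\cdot,z)$ at $\omega_0$.

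The second is a theorem of Galkowski and Zworski [GZ21, Theorem 2]. Let $Q$ be a differential operator with analytic coefficients and real principal symbol $q$. Let $\Lambda\subset q^{-1}(0)$ be a conic Lagrangian on which $dq\ne0$ and the Hamiltonian field $H_q$ is radial. If $v$ is smooth and $Qv$ is analytic, then the analytic wave front set of $v$ does not meet $\Lambda$.

**Lemma 15.** *The multiplicity of $\lambda$ in Definition 1 is the order of vanishing of $D(\cdot,z)$ at $\omega=-i\lambda$.*

*Proof.* A function $e^{\omega t_*}\sum_lt_*^lv_l$ solves the Klein–Gordon equation if and only if, for all $l$,
$$(P(\omega)+z)v_l=-(l+1)(L_1+2\omega L_2)v_{l+1}-(l+1)(l+2)L_2v_{l+2}.\tag{24}$$

Let $e^{\omega t}\sum_lt^lu_l\in\mathcal M_\delta(\omega)$. Since (17) is a polynomial identity in $\omega$, the functions $v_l=\iota u_l$ satisfy (24) on $Y$. By descending induction on $l$, they are smooth on $Y$. By Lemma 11, they are also holomorphic in $\rho$ near $0$, with values in $C^\infty(H)$. Being even, they are holomorphic in $\mu$, so they extend across $\mu=0$ as solutions. Thus $\iota$ embeds $\mathcal M_\delta(\omega)$ in the space of generalized modes.

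Conversely, consider a generalized mode. In the coordinates $(\mu,y)$, with dual variables $(\xi,\eta)$, the operator $P(\omega)$ has analytic coefficients. Its principal symbol is real, and has the form
$$q=4\mu\xi^2+|\eta|_h^2+\mu\,\mathcal O\big((|\mu\xi|+|\eta|)^2\big).$$
Over $\mu=0$, the characteristic set is the Lagrangian $\{\mu=0,\ \eta=0\}$. On it, $dq=4\xi^2d\mu$ and $H_q=-4\xi^2\partial_\xi$.

We apply the theorem of Galkowski and Zworski on this set, and analytic elliptic regularity elsewhere. By (24) and descending induction, the $v_l$ are analytic for $0\le\mu<\rho_0^2$. Their even extensions to $X$ are then holomorphic in $\rho$ in a complex neighbourhood of $[-\rho_1,\rho_1]$. Hence they belong to $\mathcal A$ when $\delta$ is small enough, and by (16) the mode comes from an element of $\mathcal M_\delta(\omega)$.

So every finite-dimensional space of generalized modes comes from $\mathcal M_\delta(\omega)$ for some $\delta$. Since $\dim\mathcal M_\delta(\omega)$ does not depend on $\delta$, the lemma follows. ∎

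### 6.4 Counting the frequencies

**Lemma 16.** *For every $z\in\mathbb C$, the function $D(\cdot,z)$ has $\mathcal O(r^n)$ zeros of modulus less than $r$.*

*Proof.* Choose $\omega_0$ with $D(\omega_0,z)\ne0$, and write
$$(I+K(\omega_0,z))^{-1}(I+K(\omega_0+\nu,z))=I+\nu B_1+\nu^2B_2 .$$
By Lemma 9 and the polar decomposition, $B_2=B'B''$, where the singular values of $B'$ and $B''$ are $\mathcal O(j^{-1/n})$. The same bound holds for $B_1$, and hence for
$$\mathcal B=\begin{pmatrix}-B_1&-B'\\B''&0\end{pmatrix}\quad\text{on }E\oplus E .$$

Taking a Schur complement shows that $I-\nu\mathcal B$ equals $(I+\nu B_1+\nu^2B_2)\oplus I$ up to invertible triangular factors that are holomorphic in $\nu$. So the zeros of $D(\cdot,z)$ are the numbers $\omega_0+1/e_j$, with multiplicity, where the $e_j$ are the non-zero eigenvalues of $\mathcal B$. Order them by decreasing modulus. Weyl's inequality gives
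$$|e_j|^j\le s_1(\mathcal B)\cdots s_j(\mathcal B)\le C^j(j!)^{-1/n}.$$
Thus $|e_j|\le C'j^{-1/n}$, which proves the lemma. ∎

### 6.5 Summary

*Proof of Proposition 5.* By Lemma 15, the zeros of $D(\cdot,z)$ are the numbers $-i\lambda_j(z)$, with multiplicity. Point 1 is then Lemma 16, and point 2 is Lemma 13.

By Lemma 14, $D$ does not vanish on $S\times[z_1,\infty)$, and $\Theta=\operatorname{tr}R^p$ there. This gives point 3. Point 4 follows from (19) and (20) with $l=p$.

Finally, (22) shows that $G_\delta$ is the function $G$ defined in (10), so point 5 is (23). ∎

## References

[ABT24] P. Arnaudo, G. Bonelli, A. Tanzini, *One loop effective actions in Kerr-(A)dS black holes*, arXiv:2405.13830.

[AC71] J. Aguilar, J.-M. Combes, *A class of analytic perturbations for one-body Schrödinger Hamiltonians*, Comm. Math. Phys. 22 (1971).

[AD10] R. Aros, D. E. Díaz, *Functional determinants, generalized BTZ geometries and Selberg zeta function*, arXiv:0910.0029.

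[ADLS22] D. Anninos, F. Denef, Y. T. A. Law, Z. Sun, *Quantum de Sitter horizon entropy from quasicanonical bulk, edge, sphere and topological string partition functions*, JHEP 01 (2022), 088.

[ASV16] P. Arnold, P. Szepietowski, D. Vaman, *Computing black hole partition functions from quasinormal modes*, arXiv:1603.08994.

[AV64] M. S. Agranovich, M. I. Vishik, *Elliptic problems with a parameter and parabolic problems of general type*, Russian Math. Surveys 19 (1964).

[CIM23] Y. Chen, V. Ivo, J. Maldacena, *Comments on the double cone wormhole*, arXiv:2310.11617.

[DHS10] F. Denef, S. A. Hartnoll, S. Sachdev, *Black hole determinants and quasinormal modes*, Class. Quantum Grav. 27 (2010), 125001.

[Gér21] C. Gérard, *The Hartle–Hawking–Israel state on spacetimes with stationary bifurcate Killing horizons*, Rev. Math. Phys. 33 (2021).

[Gru96] G. Grubb, *Functional calculus of pseudodifferential boundary problems*, 2nd ed., Birkhäuser, 1996.

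[GS71] I. C. Gohberg, E. I. Sigal, *An operator generalization of the logarithmic residue theorem and the theorem of Rouché*, Math. USSR Sb. 13 (1971).

[GZ21] J. Galkowski, M. Zworski, *Analytic hypoellipticity of Keldysh operators*, Proc. London Math. Soc. 123 (2021).

[Hun86] W. Hunziker, *Distortion analyticity and molecular resonance curves*, Ann. Inst. H. Poincaré Phys. Théor. 45 (1986).

[HZ24] M. Hitrik, M. Zworski, *Overdamped QNM for Schwarzschild black holes*, arXiv:2406.15924.

[Jéz22] M. Jézéquel, *Upper bound on the number of resonances for even asymptotically hyperbolic manifolds with real-analytic ends*, arXiv:2209.06064.

[JMMRA22] J. L. Jaramillo, R. P. Macedo, O. Meneses-Rojas, B. Raffaelli, L. Al Sheikh, *A Weyl's law for black holes*, arXiv:2212.05570.

[KM99] V. Kozlov, V. Maz'ya, *Differential equations with operator coefficients*, Springer, 1999.

[KMS20] C. Keeler, V. L. Martin, A. Svesko, *Connecting quasinormal modes and heat kernels in 1-loop determinants*, SciPost Phys. 8 (2020), 017.

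[LP22] Y. T. A. Law, K. Parmentier, *Black hole scattering and partition functions*, JHEP 10 (2022), 039.

[LV15] M. Lesch, B. Vertman, *Regularizing infinite sums of zeta-determinants*, Math. Ann. 361 (2015).

[See69] R. Seeley, *The resolvent of an elliptic boundary problem*, Amer. J. Math. 91 (1969).

[Sim05] B. Simon, *Trace ideals and their applications*, 2nd ed., Amer. Math. Soc., 2005.

[SSS18] P. Saad, S. H. Shenker, D. Stanford, *A semiclassical ramp in SYK and in gravity*, arXiv:1806.06840.

[Stu26] T. Stucker, *Semiclassical estimates near threshold energies and resonance counting on Schwarzschild black holes*, arXiv:2607.15145.

[Vas13] A. Vasy, *Microlocal analysis of asymptotically hyperbolic and Kerr–de Sitter spaces*, Invent. Math. 194 (2013).

[Vor87] A. Voros, *Spectral functions, special functions and the Selberg zeta function*, Comm. Math. Phys. 110 (1987).

[War15] C. M. Warnick, *On quasinormal modes of asymptotically anti-de Sitter black holes*, Comm. Math. Phys. 333 (2015).
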